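\documentclass{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathbf i}
\newcommand{\1}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
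\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator*{\Res}{Res}

\title{The Gaussian Free Field for Jack Tilings of Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider lozenge tilings weighted by the Pieri coefficients of Jack polynomials, an interacting dimer model with parameter $\theta=\beta/2$. The domain is a polygon whose horizontal sides lie on two lines, with any number of sides on each line. For every positive $\theta\ne1$ and every such polygon that is nondegenerate and in general position, we prove that the height fluctuations converge to the Gaussian free field in the Kenyon--Okounkov complex structure. The interaction changes only the variance. The proof uses an exact loop equation along paths crossing the polygon, which determines the fluctuations up to finitely many modes. These modes are carried by the bitangents of the arctic curve, and we exclude them by a surgery argument.
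\end{abstract}
\maketitle

\section{Introduction}

Given partitions $\mu\subset\lambda$ with at most $N$ parts, consider the chains that lead from $\mu$ to $\lambda$ by adding $T$ vertical strips. Such a chain can be viewed as a skew plane partition, as $N$ nonintersecting paths, or as a lozenge tiling. When $\mu$ and $\lambda$ have a bounded number of corners, the tiled domain is a polygon. Weighting each step by a Pieri coefficient of the Jack polynomials gives a random \emph{Jack tiling}. For Jack parameter $\theta=1$ the measure is uniform. For $\theta\neq1$ the lozenges in each row interact, and the determinantal formulas of the dimer model are lost.

Kenyon and Okounkov \cite{KO} conjectured that the height fluctuations of dimer models are given by the Gaussian free field (GFF), in a complex structure determined by the limit shape. Ahn \cite{A} showed that this prediction survives the Macdonald interaction, of which the Jack interaction is a limit, for skew plane partitions without a ceiling. His measures are Macdonald processes, and the proof rests on contour integral formulas for their moments. This leaves open whether the universality depends on having solvable boundary conditions.

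For $\theta=1$ it does not. After work on trapezoids \cite{P}, on polygons with one upper side \cite{H1} and on gluings of trapezoids \cite{BoGG}, Huang \cite{H2} recently treated general nondegenerate simply connected polygons, using the inverse Kasteleyn matrix. Much less is known with interactions. Weakly interacting dimers with a flat limit shape were treated in \cite{GMT}. For general $\theta$, the dynamical loop equation of Gorin and Huang \cite{GoH} applies when the chain has explicit Markov transitions, which allows one of the two ends to be arbitrary. When both ends have several corners, the partition function is a skew Jack polynomial for which no product formula is available. In this case we know of no asymptotic result finer than the large deviation principle of Guionnet and Huang \cite{GuH}.

We prove the Kenyon--Okounkov conjecture in this case, for interactions of any strength and with any number of corners at both ends (Theorem \ref{thm:main}). The polygon must be in general position, which excludes some symmetric examples. We do not treat the $q$-deformed weights, or horizontal sides at intermediate times.

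Our main tool is an exact identity obtained by running an auxiliary particle, the \emph{ghost}, across the polygon. It says roughly that the exponential of an X-ray transform of the tiling is a rational function. The identity is in the spirit of Nekrasov's equations \cite{N,BGG,DK}. Its proof follows the method of quasi-invariants for deformed Macdonald operators \cite{Ch,SV,HLNR}, and its conclusion resembles the rationality of the exponential transform of a quadrature domain \cite{GP}. We extract estimates from it by taking high moments, as in \cite{BMP}.

The identity leaves finitely many unknowns, one for each bitangent of the arctic curve. Each unknown counts paths which leave the liquid region along the bitangent and return to it at an angle. We show that such paths are exponentially unlikely. The difficulty is that the interaction may be attractive, so one must rule out that it binds paths together.

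Section \ref{sec:model} states the result. Section \ref{sec:loop} proves the loop equation, and Section \ref{sec:asymp} derives a priori bounds from it. Section \ref{sec:cpx} concerns the limit shape, and Section \ref{sec:frozen} excludes the stray paths. Section \ref{sec:gff} completes the proof. A spectral estimate is deferred to the Appendix.

\begin{notation}
$\HH$ is the upper half plane, $\ii=\sqrt{-1}$, and $\|\cdot\|_k$ is the $L^k(\P)$ norm. The symbol $\oint$ includes the factor $1/(2\pi\ii)$, and its contour encloses all singularities. We write $\cD$ for the compactly supported Gevrey functions of order $5/4$ on $\R^2$, and $\cD'$ for the dual space. The class $\cD$ contains cutoff functions and is stable under multiplication by real analytic functions. Its Fourier transforms decay like $\exp(-c|\xi|^{4/5})$.
\end{notation}

\section{Model and Results}\label{sec:model}

\subsection{Jack Tilings}
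Fix $\theta>0$ with $\kappa:=\theta-1\ne0$. Encode a partition by the particles $x_j=\lambda_j-\theta j$, $1\le j\le N$. For $S\subset\{1,\dots,N\}$ put
\[ \mathsf w_S(x)=\prod_{i\in S,\ j\notin S}g(x_i-x_j),\qquad g(u)=\frac{u+\theta}{u}. \]
The Jack polynomials $\hat P_\lambda=P_\lambda/P_\lambda(1^N)$ satisfy the Pieri rule \cite[VI.6, VI.10]{Mac}
\begin{equation}\label{eq:pieri}
\prod_j(1+yz_j)\,\hat P_\lambda(z)=\sum_Sy^{|S|}\,\mathsf w_S(x)\,\hat P_{\lambda+\1_S}(z),
\end{equation}
and $\mathsf w_S(x)=0$ if $\lambda+\1_S$ is not a partition. Given $x(0)$ and $x(T)$, a \emph{Jack tiling} is a random sequence $x(s+1)=x(s)+\1_{S_s}$, $0\le s<T$, with probability proportional to $\prod_s\mathsf w_{S_s}(x(s))$.

Regard particle $j$ as a rod $[x_j-\theta,x_j]$ moving at constant speed between integer times, and rescale space and time by $\e=1/T$. On the strip $\R\times[0,1]$, let $\rho_\e(x,t)$ be the indicator of the rods and $J_\e(x,t)$ the indicator of the moving rods. Put $H_\e=\int_{-\infty}^x\rho_\e$, so that $\partial_tH_\e=-J_\e$. The \emph{height function} $h_\e=H_\e/(\theta\e)$ counts the paths to the left of a point.

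Fix disjoint intervals $[a_k,a_k']$, $k\le d_0$, and disjoint intervals $[b_k,b_k']$, $k\le d_1$, of the same total length. Let $d=d_0+d_1$. We assume that the rods fill $d_0$ intervals at $t=0$ and $d_1$ intervals at $t=1$, with endpoints within $O(\e)$ of these. We also assume that the increasing measure preserving map between the two unions moves all points by amounts in a compact subset of $(0,1)$. Then such data exist and admit tilings for every $\theta$ and all small $\e$. The intervals are the horizontal sides of a polygon with $3d$ sides. We call $p$ the \emph{slope} of the line $x=w+pt$. A \emph{corner line} is a line of slope $0$ or $1$ through an endpoint of a horizontal side.

\subsection{Results}
By \cite[Theorem 1.6]{GuH}, for every $\eta>0$,
\begin{equation}\label{eq:lln}
\P\big(\sup|H_\e-\cH|>\eta\big)\le Ce^{-c/\e^2},
\end{equation}
where $\cH$ is the limit shape of \emph{uniform} lozenge tilings of the polygon. Write $\rho=\partial_x\cH$ and $J=-\partial_t\cH$. In the liquid region $\cL$, the complex slope $\fp(x,t)\in\HH$ is defined by the first two of the equations
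\begin{equation}\label{eq:slope}
\pi J=-\arg(1-\fp),\qquad \pi(\rho-J)=\arg\fp,\qquad \partial_t\fp+\fp\,\partial_x\fp=0,
\end{equation}
and it satisfies the third \cite[Theorem 1]{KO}.

\begin{definition}
The polygon is \emph{regular} if there is an irreducible real polynomial $Q(w,p)$ of degree $d$, whose zero set $\cQ$ has genus zero, such that the following hold.
\begin{enumerate}
\item[(R1)] The polynomial $p\mapsto Q(x-pt,p)$ has only real roots outside $\cL$. In $\cL$, its only root in $\HH$ is $\fp$. The map $(x,t)\mapsto(x-\fp t,\fp)$ is a homeomorphism from $\cL$ onto the half $\{\Im p>0\}$ of $\cQ$. The \emph{arctic curve} $\partial\cL$ is the real dual curve of $\cQ$. It is a simple closed curve, locally convex away from its cusps, which is tangent to the lines of the $3d$ sides and touches each horizontal side. Off $\overline\cL$ and the corner lines, $(\rho,J)$ is locally equal to $(0,0)$, $(1,0)$ or $(1,1)$.
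\item[(R2)] The singular points of $\cQ$ in the $(w,p)$-plane are ordinary nodes with real branches and $p\ne0,1$. The corresponding lines $x=w+pt$ are the \emph{bitangents}. No bitangent passes through a cusp, or meets the arctic curve at a point of another bitangent or of a corner line.
\end{enumerate}
\end{definition}

\begin{remark}
Condition (R1) is the description of the limit shape of a nondegenerate polygon in \cite[Theorem 2, Sections 1.8 and 3]{KO}, where it is also shown that all singular branches of $\cQ$ are real. Condition (R2) is one of general position. In the coordinates $(w,w+p)$, the curve $\cQ$ lies in $\mathbb P^1\times\mathbb P^1$ and is generically nodal, and points $(x,t)$ correspond to $(1,1)$-curves through $(\infty,\infty)$. Only finitely many $(1,1)$-curves through a node have triple contact with $\cQ$, or are tangent to it and contain a second node. Generic M\"obius changes of the two coordinates move $(\infty,\infty)$ off these curves, and also move the corner lines.
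\end{remark}

The half $\{\Im p>0\}$ of $\cQ$ is conformally a half plane, so (R1) gives a homeomorphism $\zeta:\cL\to\HH$. Let $\fH$ be the $\zeta$-pullback of the GFF, extended by zero outside $\cL$. It is the centered Gaussian field with covariance $-\frac1{2\pi}\log\big|\frac{\zeta-\zeta'}{\zeta-\bar\zeta'}\big|$.

\begin{theorem}\label{thm:main}
Let $\theta\in(0,\infty)\setminus\{1\}$ and let the polygon be regular. As $\e\to0$,
\[ \Big\{\sqrt{\pi\theta}\iint(h_\e-\E h_\e)\,\varphi\,dx\,dt\Big\}_{\varphi\in\cD}\longrightarrow\Big\{\iint_\cL\fH\,\varphi\,dx\,dt\Big\}_{\varphi\in\cD} \]
in the sense of finite dimensional distributions and of all joint moments.
\end{theorem}

Since $h_\e-\E h_\e$ has bounded support, $\varphi$ may be any real analytic function on the strip.

\section{A Loop Equation Along Paths}\label{sec:loop}

A \emph{ghost} is a continuous path $z(t)$ with $z(0)=w$ and slope $\Delta_s\in\mathbb C$ on $[\e s,\e(s+1)]$. Its weight is
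\[ W=\exp\iint\frac{(\dot z(t)-1)J_\e(x,t)}{(z(t)-x)^2}\,dx\,dt. \]
For a function $u(x,t)$, define a linear statistic of the particles and the ghost by
\[ \mathsf M[u]=\theta\e\sum_{s<T}\int_0^1\Big(\sum_ju(\e x_j(s)-\e\kappa v,\e s)+\frac1\kappa\,u(z(\e s)+\e v,\e s)\Big)dv. \]
Let $A$ be the monic polynomial whose roots are the right endpoints of the $d_0$ rescaled initial blocks of rods. Let $B$ be the one whose roots are the left endpoints of the $d_1$ final blocks. Finally, let $\cG_p$ be the linear functional on polynomials in $\Delta=(\Delta_s)$ given by
\[ \cG_p\exp\Big(\sum_s\lambda_s\Delta_s\Big)=\prod_s(1-p+pe^{\kappa\lambda_s})^{1/\kappa}. \]
It need not come from a probability measure.

\begin{theorem}\label{thm:loop}
For all $p$ and all polynomials $\phi,F,u_1,\dots,u_m$,
\[ \E\,\cG_p\oint\phi(w)\,A(w)B(z(1))\,W\,F(\mathsf M[u_1],\dots,\mathsf M[u_m])\,dw=0. \]
\end{theorem}

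\begin{proof}
The integral is a polynomial in $\Delta$, so the left side is a polynomial in $p$. It is continuous in $\theta$, and we may take $\theta$ irrational. We use unscaled coordinates. Since $\log g(z-x_j)$ is the integral of $(z-x)^{-1}$ over the $j$th rod,
\[ W=\prod_s\prod_{j\in S_s}\frac{g(z_s-x_j(s))}{g(z_{s+1}-x_j(s)-1)}. \]
Let $y$ be a formal variable and $c_n=\binom{1/\kappa}{n}y^n$. Let $x$ range over a generic coset of $\mathbb Z^N$. On Laurent series $\Phi(x,z)$ in $y$ with coefficients rational in $z$, define
\[ \cM\Phi(x,z)=\sum_S\sum_{n\ge0}\mathsf w_S(x)\,c_n\prod_{j\in S}\frac{g(z-x_j)}{g(z+\kappa n-x_j-1)}\ \Phi(x+\1_S,z+\kappa n). \]
Call $\Phi$ \emph{admissible} if its only poles are simple ones at the $x_i$, and
\begin{equation}\label{eq:adm}
y\Res_{z=x_i}\Phi(x,z)=-\theta\prod_{j\ne i}g(x_i-x_j)\ \Phi(x+\1_i,x_i-\kappa).
\end{equation}

\emph{$\cM$ preserves admissibility.} Fix $i$ and put $u_j=x_i-x_j$. For $i\notin S$ we have
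\[ g(u-\theta)g(-u)=1,\qquad yc_{n-1}g(-\kappa n)=-c_n,\qquad \mathsf w_{S\cup i}=\mathsf w_S\prod_{j\notin S\cup i}g(u_j)\prod_{j\in S}g(u_j-\theta). \]
For $j\in S$, the pole of $\Phi$ at $z+\kappa n=x_j+1$ is cancelled by a zero of $1/g$. The remaining poles are at the points $z=x_i-\kappa n$. For $n\ge1$ such a pole occurs in the terms $(S,n)$ and $(S\cup i,n-1)$ with $i\notin S$. The two residues are
\[ \mp\,\theta y^{-1}c_n\mathsf w_S\prod_{j\notin S\cup i}g(u_j)\prod_{j\in S}g(u_j-\kappa n)\ \Phi(x+\1_{S\cup i},x_i-\kappa), \]
so they cancel. At $z=x_i$, both sides of \eqref{eq:adm} for $\cM\Phi$ are equal to
\[ -\theta\sum_{S\not\ni i}\sum_{n\ge0}\mathsf w_{S\cup i}(x)\,c_n\prod_{j\in S}\frac{g(u_j)}{g(u_j+\kappa n-\theta)}\ \Phi(x+\1_{S\cup i},x_i+\kappa n-\kappa). \]
On the left, a summand with $n\ge1$ comes from the term $(S\cup i,n-1)$, and one with $n=0$ from $(S,0)$. On the right it comes from $(S,n)$, while the terms with $i\in S$ vanish because $g(-\theta)=0$.

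\emph{Insertions.} Each summand of $\mathsf M[u]$ takes the same value at $(x,x_i)$ as at $(x+\1_i,x_i-\kappa)$. Multiplication by it therefore preserves admissibility.

\emph{Boundary conditions.} Shift $x(0)$ and $x(T)$ by the same generic vector. Set $\Phi_T(x(T),z)=B(z)$. For $x=x(T)-\1_i$ set
\[ \Phi_T(x,z)=-\frac{B(x_i-\kappa)}{y}\,g(z-x_i)\prod_{j\ne i}\frac{z-x_j+\theta}{x_i-x_j}, \]
and let $\Phi_T=0$ for all other $x$. This function is admissible. Apply $\cM$ to it $T$ times, inserting the factors of each monomial of $F$ at their times. The result $\Phi_0$ is admissible.

Now let the shift tend to zero. No $x_i-x_j$ vanishes, since $\theta$ is irrational. The values of $\Phi_T$ at $x(T)-\1_i$ do not contribute to $\Phi_0(x(0),w)$. Indeed, if particle $i$ is leftmost in its final block then the factor $B$ vanishes, and otherwise $x(T)-\1_i$ cannot be reached. By \eqref{eq:adm}, $\Phi_0(x(0),w)$ has no pole at $x_i(0)$ when $x_{i-1}(0)=x_i(0)+\theta$. Hence $A(w)\Phi_0(x(0),w)$ has no poles, and its integral against $\phi$ vanishes. Summation against $c_n$ with $\Delta_s=\kappa n$ is $(1+y)^{1/\kappa}\cG_p$ with $p=y/(1+y)$. This proves the theorem.
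\end{proof}

From now on $p$ is real and $q=\sqrt{1+p^2}$. We write $\Delta=p$ for the straight ghost, and put $\ell=\frac\e q\sum_s|\Delta_s-p|$.

\begin{lemma}\label{lem:G}
Suppose $\Phi(\Delta)$ is entire and $|\Phi|\le C_0e^{K\ell}$, where $1\le K\le c\e^{-1/2}$. Then $\cG_p$ applied to the Taylor series of $\Phi$ at $p$ converges absolutely, and
\[ \cG_p\Phi=\Phi(p)+\frac{\kappa p(1-p)}2\sum_s\partial_s^2\Phi(p)+O(C_0\e^2K^4)=\Phi(p)+O(C_0\e K^2), \]
uniformly in $p$.
\end{lemma}

\begin{proof}
By Cauchy's estimates, a derivative of order $m$ at $p$ is at most $C_0(e\e K/q)^m$. We have $\cG_p\Phi=\prod_sk(\partial_s)\Phi(p)$, where
\[ k(\lambda)=e^{-p\lambda}(1-p+pe^{\kappa\lambda})^{1/\kappa}=1+\tfrac12\kappa p(1-p)\lambda^2+\cdots \]
is analytic and bounded for $|\lambda|\le c/q$. Expand the product of these $1/\e$ factors.
\end{proof}

\section{Asymptotics}\label{sec:asymp}

This section bounds the fluctuations in terms of finitely many random variables. On the strip put
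\[ X=(H_\e-\cH)/\e,\qquad Y=(\rho_\e-\rho)/\e,\qquad Z=(J_\e-J)/\e, \]
and extend these by zero. For compactly supported $U$, write $U^\sharp(w,p)=\la U,(w+pt-x)^{-2}\ra$. The straight ghost has weight $e^\Lambda$ with
\begin{equation}\label{eq:Lambda}
\Lambda(w,p)=(p-1)J_\e^\sharp=p(p-1)\rho_\e^\sharp+(p-1)\Big[\int\frac{\rho_\e(x,t)\,dx}{w+pt-x}\Big]_{t=0}^{t=1},
\end{equation}
by the continuity equation. Split the Laurent series at $w=\infty$ as
\[ A(w)B(w+p)e^{\Lambda}=P(w,p)+\cR(w,p),\qquad\cR=O(1/w). \]
Then $P$ is a polynomial in $(w,p)$, equal to $w^{d_0}(w+p)^{d_1}$ plus terms of total degree less than $d$. A subscript $0$ denotes the same objects for the limit shape. Let
\[ \sigma=1+|P-P_0|/\e, \]
where $|\cdot|$ is a norm on the coefficients. Note that $\sigma\le C/\e$.

\begin{proposition}\label{prop:apriori}
There are random variables $\Theta$, bounded in every $L^k$ uniformly in $\e$, such that each Laurent coefficient of $\cR$ is $O(\e\Theta)$ and
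\[ |\la X,\varphi\ra|\le C_\varphi(\sigma+\Theta),\qquad\varphi\in\cD. \]
Here $C_\varphi$ depends only on the support and a Gevrey norm of $\varphi$. Moreover $A_0B_0e^{\Lambda_0}=P_0$.
\end{proposition}

Taking logarithms, we obtain the following identities of Laurent coefficients when $H_\e\to\cH$:
\begin{equation}\label{eq:lin}
(p-1)Z^\sharp=\frac{P-P_0+\cR}{\e P_0}+\mathfrak c+o(\sigma+\Theta),\qquad pY^\sharp=Z^\sharp+\mathfrak c'+o(1).
\end{equation}
The \emph{corner terms} $\mathfrak c,\mathfrak c'$ are bounded deterministic combinations of the functions $(w-a)^{-1}$ and $(w+p-b)^{-1}$, where $a\in\{a_k,a_k'\}$ and $b\in\{b_k,b_k'\}$.

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
All bounds are uniform in $p$. The singularities of $\Lambda$ lie in a real interval $I$ of length $O(q)$. For $\eta\le1$, let $\mathcal C_\eta$ be the rectangle with horizontal sides $\Im w=\pm q\eta$ and vertical sides at distance $q$ from $I$. On it $|\Lambda|\le C/\eta$. Put
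\[ r(K)=q^{-d-1}\oint e^{-\ii Kw/q}ABe^\Lambda\,dw,\qquad\text{so that}\qquad\cR=-\ii q^d\int_0^\infty r(K)e^{\ii Kw/q}\,dK\quad(w\in\HH). \]
We have $r(-K)=\overline{r(K)}$. The choice $\eta=(1+K)^{-1/2}$ gives $|r(K)|\le Ce^{C\sqrt K}$ for $K\ge0$.

\emph{Step 1: $r$ is of order $\e$.} Fix $k$ and a large $\alpha$, and consider the finite quantity
\[ S=\sup_{0<\eta\le1}\ \sup_{\Im w=q\eta}\ \e^{-1}q^{-d}e^{-\alpha/\eta}\|\cR(w,p)\|_{2k}. \]
We claim that
\begin{equation}\label{eq:rbound}
\|r(K)\|_{2k}\le C_\alpha\,\e\,(1+S)^{1/2}\exp\big((\sqrt{3\alpha}+C)\sqrt K\big),
\end{equation}
with $C$ independent of $\alpha$. This is trivial for $K\ge\log^2\e$, so assume the opposite.

Define $\tilde r$ like $r$, with integration variable $w'$, but replace $\rho_\e^\sharp$ in \eqref{eq:Lambda} by $\e\mathsf M[(w'+pt-x)^{-2}]$. The contour now also encloses the ghost, and $\tilde r$ is an entire function of the ghost. Let $(1+K)^{-1/2}\le\eta\le1$. Place $w$ on $\mathcal C_\eta$ enlarged by $q\ell$, and place $w'$ a further $q(\eta+\ell)$ outside. Then $|\log W|\le C(1+\ell)/\eta$, and the replacement changes $\Lambda(w')$ by $O(\e/\eta^3)$. Hence
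\begin{equation}\label{eq:rtilde}
|(\tilde r-r)(\pm K)|\le C\e\exp\big(2K\eta+C\sqrt K+C(1+K)\ell\big).
\end{equation}

Apply Theorem \ref{thm:loop} with $\phi=e^{-\ii Kw/q}$ and $F=\tilde r(K)^{k-1}\tilde r(-K)^k$. This is allowed because, by Lemma \ref{lem:G}, the left side is analytic in complex $K$ for $|K|\le c\e^{-1/2}$, and the theorem applies to each Taylor coefficient. Expanding $F$ in powers of $\tilde r-r$ gives terms of size $|r|^{2k-1-j}|\cG_p\Phi_j|$, where
\[ \Phi_j=q^{-d-1}\oint e^{-\ii Kw/q}\,ABW\prod_{i=1}^j(\tilde r-r)(\pm K)\,dw. \]
By Lemma \ref{lem:G} and \eqref{eq:rtilde} with the smallest $\eta$, we have $\cG_p\Phi_j=\Phi_j(p)+O(\e^{j+1}e^{C\sqrt K})$. Also $\Phi_0(p)=r(K)$, which produces the term $\E|r|^{2k}$.

For $j\ge1$ we may replace $ABW$ by $\cR$ in $\Phi_j(p)$, since the other factors are entire in $w$. On the vertical sides of $\mathcal C_\eta$ we have $\|\cR\|_{2k}\le C_\alpha\e q^dS$. This follows from Levinson's theorem \cite[VII.D.7]{K}: analytic functions bounded by $M(\Im w)$, where $\int\log^+\log^+M<\infty$, are locally uniformly bounded. Therefore
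\[ \|\Phi_j(p)\|_{2k}\le C_\alpha\e^{j+1}S\exp\big(\alpha/\eta+(2j+1)K\eta+C\sqrt K\big). \]
Choose $\eta^2=\min\big(1,\frac{\alpha}{(2j+1)K}\big)$. H\"older's inequality shows that either $\|r\|_{2k}\le C\e e^{C\sqrt K}$, or for some $j\ge1$,
\[ \|r\|_{2k}^{j+1}\le C_\alpha\e^{j+1}(1+S)\exp\big((2\sqrt{(2j+1)\alpha}+C)\sqrt K\big). \]
Since $2\sqrt{2j+1}/(j+1)\le\sqrt3$, this proves \eqref{eq:rbound}. For large $\alpha$ we have $(\sqrt{3\alpha}+C)^2<4\alpha$. Inserting \eqref{eq:rbound} in the formula for $\cR$ then gives $S\le C_\alpha(1+S)^{1/2}$, so $S$ is bounded.

\emph{Step 2: inversion.} Put $\Theta_p=\e^{-1}\int_0^\infty|r(K)|e^{-K^{3/5}}dK$ and $\Theta=\int_\R\Theta_p\,q^{-2}dp$. By Step 1, $\Theta$ is bounded in every $L^k$. For $\Im w=q\eta$ we have $|\cR|\le\e q^d\Theta_p\exp(C\eta^{-3/2})$. Levinson's theorem then bounds the Laurent coefficients of $\cR$, which are polynomials in $p$. With \eqref{eq:lln} this gives $\cR_0=0$.

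It follows that $|e^{\Lambda-\Lambda_0}-1|\le\e(\sigma+\Theta_p)\exp(C\eta^{-3/2})$. Since $|\Lambda-\Lambda_0|\le C/\eta$, differentiation gives a bound of the same form for $q\,\partial_w(\Lambda-\Lambda_0)$. Integrate it against $e^{-\ii Kw/q}$ over $\mathcal C_\eta$ with $\eta=(1+K)^{-2/5}$, using Levinson's theorem on the vertical sides. By \eqref{eq:Lambda},
\[ |\tau(\tau+\xi)\hat Y(\xi,\tau)|\le C(\sigma+\Theta_p)e^{CK^{3/5}},\qquad(\xi,\tau)=\pm\tfrac Kq(1,-p). \]
Here $d\xi\,d\tau=K\,dK\,dp/q^2$. Hence $|\la Y,\partial_t(\partial_t+\partial_x)\psi\ra|\le C_\psi(\sigma+\Theta)$ for $\psi\in\cD$. Finally $\la X,\varphi\ra=\la Y,\int_x^\infty\varphi\ra$, and on the support of $Y$ the last test function has the form $\partial_t(\partial_t+\partial_x)\psi$.
\end{proof}

We also need regularity in time. Fix a Gevrey bump $\chi$ of integral one supported in $(0,1)$. Let $\chi_\delta(t)$ denote $\delta^{-1}\chi(t/\delta)$ or $\delta^{-1}\chi((1-t)/\delta)$.

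\begin{lemma}\label{lem:time}
For all $n,k$ and $\delta\in(0,1)$ we have, for small $\e$,
\begin{gather*}
\E\la Y,x^n\chi_\delta\ra^{2k}\le C\big(\delta\|\sigma\|_{2k}^{2k}+\|\sigma\|_{2k}^{2k-1}\big),\qquad\operatorname{Var}\la Y,x^n\chi_\delta\ra\le C\delta\|\sigma\|_2^2,\\
\operatorname*{ess\,sup}_t\ \E\Big|\int x^n(J_\e-J)(x,t)\,dx\Big|^2\le C\e\|\sigma\|_2^2 .
\end{gather*}
\end{lemma}

\begin{proof}
The power sum $\sum_jx_j^n$ is the eigenvalue on $\hat P_\lambda$ of a differential operator $D$ of order $n$ (a polynomial in the Sekiguchi operators \cite[VI.3]{Mac}). By \eqref{eq:pieri}, one step is multiplication by $\Gamma=\prod_j(1+z_j)$. The operator $\Gamma^{-s}D\Gamma^s$ is a polynomial in $s$ of degree at most $n$. In particular $\int x^n\rho\,dx$ is a polynomial in $t$.

Put $m_n(t)=\int x^nY\,dx$. It follows that, at lattice times $t_1\le\dots\le t_j$, the moment $\E\,m_n(t_1)\cdots m_n(t_j)$ is a polynomial of bounded degree in $(t_1,\dots,t_j)$. Between lattice times $m_n$ is linear up to $O(\e)$. Testing against bumps with disjoint supports and using Proposition \ref{prop:apriori}, we see that the coefficients of this polynomial are $O(\|\sigma\|_j^j)$. The first two bounds follow because $m_n(0)$ and $m_n(1)$ are bounded and deterministic. In the third, the integral is an increment of $m_{n+1}/(n+1)$ over one step, up to $O(\e)$.
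\end{proof}

\section{Complex Structure of the Liquid Region}\label{sec:cpx}

This section is deterministic. We identify $P_0$, describe the fields whose transform is rational, and compute the covariance produced by the loop equation.

We first record some consequences of (R1). The functions $p$, $-w$ and $w+p$ map the half of $\cQ$ into $\HH$, so they have no critical points on the real circle of its normalization. In particular $p$ is strictly monotone along the arctic curve. The $d$ poles of $p$ correspond to the points where the arctic curve touches the horizontal sides. At the $d_0$ \emph{initial} poles, $w$ is a local coordinate and takes distinct values. The same holds for $w+p$ at the $d_1$ \emph{final} poles. Finally, $t=-\Im w/\Im p$ and $x=\Re(w+pt)$ are smooth on the closed half of $\cQ$.

\begin{lemma}
$P_0$ is a constant multiple of $Q$. We normalize $Q=P_0$.
\end{lemma}

\begin{proof}
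Let $\bar J(w)=\int_0^1J(w+pt,t)\,dt$. Then $\Im\Lambda_0(w+\ii0,p)=\pi(p-1)\bar J'(w)$. For $p\ne1$ it follows that $\bar J$ is affine between the real zeros of $P_0A_0B_0$. Near a generic point of the arctic curve, $J$ has a square root singularity. Hence $\bar J'$ jumps when the line $x=w+pt$ is a generic tangent. So $P_0$ vanishes at infinitely many points of the irreducible curve $\cQ$, and the degrees agree.
\end{proof}

\begin{lemma}\label{lem:cross}
Let a bitangent touch the arctic curve at times $t_1<t_2$. There is $t_*\in(t_1,t_2)$ such that the bitangent lies outside $\overline\cL$ for $t_1<t<t_*$ and crosses the arctic curve transversally at time $t_*$.
\end{lemma}

We call this point the \emph{crossing point} of the bitangent.

\begin{proof}
By local convexity the bitangent is outside $\overline\cL$ just after $t_1$. Suppose that it stays outside until $t_2$. Then this segment and an arc of $\partial\cL$ enclose a region which lies in the strip and outside $\cL$. Along the arc, $p$ is monotone and returns to its initial value, so it passes through $\infty$. There the arc touches the boundary of the strip, and its outer side leaves the strip. This is a contradiction. Transversality follows from (R2).
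\end{proof}

Let $U\in\cD'$ be real, with compact support in the strip. Call $U$ \emph{rational} if $U^\sharp$ is a sum of real fractions of total degree at most $-2$, each with denominator dividing $p(p-1)Q$, $p(p-1)(w-a)$ or $p(p-1)(w+p-b)$. Here $a,b$ are as in the corner terms.

\begin{proposition}\label{prop:rational}
\emph{(a)} In the open strip, a rational $U$ vanishes off $\overline\cL$, the corner lines and the bitangents.

\emph{(b)} Suppose $U^\sharp=R/Q$ with $R\neq0$ and $\deg R\le d-3$. Then the moments $\int x^nU\,dx$ are polynomials in $t\in(0,1)$. Suppose they all vanish at $t=0$ and $t=1$. Then for some bitangent, near its crossing point and outside $\overline\cL$, $U$ is a nonzero constant multiple of length measure on the bitangent.
\end{proposition}

\begin{proof}
For $\xi\in\HH$ we have $\int_{-L}^L(\xi+p\tau)^{-2}dp=2L/(\xi^2-L^2\tau^2)$. As $L\to\infty$, this is an approximate identity in $\tau$ of total mass $-2\pi\ii/\xi$. Integrate $U^\sharp(z-pt,p)$ over $p\in\R$ and close the contour. For $z\in\HH$ we obtain, after testing in $t\in(0,1)$,
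\begin{equation}\label{eq:inv}
\int\frac{U(x,t)\,dx}{z-x}=-\sum_{p_j\in\HH}\Res_{p=p_j}U^\sharp(z-pt,p).
\end{equation}
Near a point $(x,t)$ as in (a), the poles of each fraction are real and simple. So the right side extends analytically across $\R$ with real values, which proves (a).

In (b), the right side of \eqref{eq:inv} is $-\sum_j\omega/dz$, where $z=w+pt$ and $\omega=R\,dw/\partial_pQ$ is a differential on $\cQ$. As $z\to\infty$ in $\HH$, the roots $p_j\in\HH$ tend to the initial poles. Therefore
\begin{equation}\label{eq:mom}
\int x^nU(x,t)\,dx=\sum_{\text{initial poles}}\Res\,(w+pt)^n\omega ,
\end{equation}
which is a polynomial in $t$.

Consider a node $(w_e,p_e)$, and put $\xi=z-w_e-p_et$. To leading order near the node,
\[ Q(z-pt,p)=c\prod_{i=1,2}\big(\xi-(t-t_i)(p-p_e)\big),\qquad c\ne0. \]
For $t_1<t<t_2$, only the first of these two roots lies in $\HH$. Its contribution to \eqref{eq:inv} has a simple pole at $\xi=0$ with residue $R(w_e,p_e)/(c(t_2-t_1))$. So it is enough to show that $R$ does not vanish at every node.

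If it did, $\omega$ would be holomorphic on the normalization of $\cQ$ away from the poles of $p$. By \eqref{eq:mom} at $t=0$, the residues of $w^n\omega$ at the initial poles sum to zero for all $n$. Since $w$ is a local coordinate with distinct values there, $\omega$ is holomorphic at these points. By the residue theorem and \eqref{eq:mom} at $t=1$, the same holds at the final poles. In genus zero this forces $\omega=0$, so $R=0$.
\end{proof}

At the straight ghost $z(t)=w+pt$, the derivative of $\log(B(z(1))W)$ in $\Delta_s$ is $\e\lambda(\e s)+O(\e^2)$, where
\[ \lambda(t)=\frac{B'}B(w+p)+\int\frac{J_\e(x,t)\,dx}{(z(t)-x)^2}-2(p-1)\int_t^1\!\!\int\frac{J_\e(x,t')\,dx\,dt'}{(z(t')-x)^3}. \]

\begin{proposition}\label{prop:cov}
Let $\phi(w)$ and $u(x,t)$ be real polynomials, and let $f(w)=\phi(w)Q(w,p)$. Then
\[ \oint f(w)\int_0^1\lambda_0(t)\int_t^1u(z(t'),t')\,dt'\,dt\,dw=\frac1\pi\,\E\big[\la\fH,f''(x-pt)\ra\la\fH,u\ra\big]. \]
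\end{proposition}

\begin{proof}
Fix $t\in(0,1)$ and $z\in\HH$. Let $\Lambda^-$ be the part of $\Lambda_0(z-pt,p)$ coming from times before $t$, and put $Q^-(z,p)=A_0(z-pt)e^{\Lambda^-}$. The function $\Lambda^-$ is analytic and bounded for $\Im p\le0$, because there $\int_0^\infty|z-x-ps|^{-2}ds\le\pi/(|p|\Im z)$. The remaining part of $\Lambda_0$ is analytic and bounded for $\Im p\ge0$. By Liouville's theorem, $Q^-$ is proportional to $\prod(p-p_j)$, over the roots $p_j\in\HH$ of $Q(z-pt,p)$.

Increasing the slope of the ghost on $[0,t]$ is the same as translating the whole ghost and then turning its first part about $z(t)$. Hence
\[ \int_0^t\lambda_0=t\,\frac{\partial_wQ}{Q}+\partial_p\log Q^-=t\,\frac{\partial_wQ}Q+\sum_{p_j\in\HH}\frac1{p-p_j}. \]
Multiplied by $f$, the first term is a polynomial and the second is bounded near $\R$. Collapsing the contour to $\R$, we find that the left side of the proposition is $-\frac1\pi\iint_\cL\psi u$, where
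\[ \psi=f(v)\,\mathfrak h,\qquad v=x-pt,\qquad\mathfrak h=\Im\frac1{p-\fp}. \]

Write $\fp=a+\ii b$. By \eqref{eq:slope}, the covariance of $\fH$ is the Green function of $-\operatorname{div}\mathcal A\nabla$, where
$\mathcal A=\frac1b\left(\begin{smallmatrix}1&a\\a&a^2+b^2\end{smallmatrix}\right)$
in the coordinates $(t,x)$. The function $\mathfrak h$ is harmonic for this operator, and $\nabla v\cdot\mathcal A\nabla v=1/\mathfrak h$. Also
\[ \mathfrak h^2\mathcal A\nabla v=-\tfrac12\Im\big((\fp-p)^{-2},\ p(\fp-p)^{-2}+2(\fp-p)^{-1}\big), \]
which is divergence free by \eqref{eq:slope}. Hence $\operatorname{div}\mathcal A\nabla\psi=f''(v)$. The function $\psi$ is bounded, because $Q(x-\fp t,\fp)=0$ gives $|f(v)|\le C|\fp-p|$. It tends to zero at all but finitely many points of $\partial\cL$. So $-\psi$ is the Green potential of $f''(v)$.
\end{proof}

\section{Paths in the Frozen Region}\label{sec:frozen}

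This section shows that the fields of Proposition \ref{prop:rational}(b) do not occur.

\begin{theorem}\label{thm:nostray}
Each crossing point has a neighborhood $\mathcal U$, and there are events $\mathcal N_\e$ with $\P(\mathcal N_\e)\le Ce^{-c/\e}$, such that the following holds. Take tilings outside $\mathcal N_\e$ with $H_\e\to\cH$, and numbers $1\le\sigma_\e=o(1/\e)$. If $X/\sigma_\e$ converges in $\cD'(\mathcal U\setminus\overline\cL)$ to a constant on each side of the bitangent, then the two constants are equal.
\end{theorem}

\subsection{Energy of a Tiling}
The endpoints of the paths are fixed. So each pair of particles widens a given gap and narrows it back equally often, up to a fixed difference. We may therefore replace the weights of these two moves by their geometric mean. This gives $\P\propto e^E$, where $E$ is the sum of
\[ V(D)=\frac12\log\frac{D^2-(\theta-\frac12)^2}{D^2-\frac14} \]
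over all steps and all pairs of a moving and a staying particle. Here $D\ge\theta+\frac12$ is their distance in the middle of the step.

The integer coordinates $y=x_j+\kappa j$ turn the configuration into an ordinary lozenge tiling. In each row, a site is a hole, a staying particle or a moving particle. On a facet of the limit shape, $y$ is asymptotically an affine function of $(x,t)$. By the symmetry $x\mapsto t-x$, we may assume that the facet at the crossing point consists of holes or of staying particles. Sites in any other state are \emph{defects}. In the first case the \emph{paths} are the trajectories of the particles. In the second they are the trajectories of the holes, and the sites of a path in a row are the hole and the moving particles over which it jumps.

For a set $\mathsf D$ of defects, let $E(\mathsf D)$ be the energy when all other sites are in the facet state. To define it for arbitrary states, extend $V$ smoothly to $\R$. Then
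\begin{equation}\label{eq:local}
|E(\mathsf D_1\sqcup\mathsf D_2)-E(\mathsf D_1)-E(\mathsf D_2)|\le C\,I(\mathsf D_1,\mathsf D_2),\qquad I=\sum|y_1-y_2|^{-2},
\end{equation}
where the sum is over $y_i\in\mathsf D_i$ in the same row. We call $I$ the \emph{interaction}. To see this, note that $|V^{(k)}(D)|\le C(1+D)^{-2-k}$, and that changing a site changes by $O(1)$ the distance of each pair surrounding it. So changing one site changes $E$ by $O(1)$, and the mixed difference at two sites is $O(|y_1-y_2|^{-2})$.

Put $(\vartheta,\Xi(b))=(\theta,1+b)$ if the paths are particles, and $(\vartheta,\Xi(b))=(1/\theta,(1-b)^{-1/\theta})$ if they are holes.

\begin{lemma}\label{lem:transfer}
For $k$ paths alone on the facet, the one step transfer matrix $\mathsf T=(e^Eb^{\,\mathrm{displacement}})$ is the matrix of multiplication by $\prod_{j\le k}\Xi(bz_j)$. The basis consists of the Jack Laurent polynomials with parameter $\vartheta$, orthonormal on the torus with weight $\prod_{i<j}|z_i-z_j|^{2\vartheta}$.
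\end{lemma}

\begin{proof}
For particles, the adjoint operator is multiplication by $\prod(1+b/z_j)$. Its Pieri coefficients are the weights of the reversed steps. An entry in the orthonormal basis is the geometric mean of the two coefficients, which is $e^Eb^{|S|}$.

For holes we use \cite[VI.10]{Mac}. In $N$ variables, the squared torus norm of $P_\lambda$ is a constant times its squared norm as a symmetric function, times $\prod_{(i,j)\in\lambda}\frac{\theta(N-i+1)+j-1}{\theta(N-i)+j}$. Letting $N\to\infty$ in the particle case, $e^E$ becomes a matrix entry of multiplication by $\sum e_rb^r$ in the orthonormal basis of symmetric functions. The duality $\lambda\mapsto\lambda'$, $\theta\mapsto1/\theta$ is an isometry taking this series to $\prod\Xi(bz_j)$. Restrict to $\lambda'$ with $k$ rows and let their lengths tend to infinity. The same norm formula gives the claim.
\end{proof}

Let $\fs(v)=\inf_{b>0}(\log\Xi(b)-|v|\log b)$. It is smooth and strictly concave in the interior of the interval of possible velocities. Since $\|\mathsf T\|\le\Xi(b)^k$, we have for $k$ paths over $n$ steps, with given endpoints and mean velocity $v$,
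\begin{equation}\label{eq:upper}
\sum e^{E}\le e^{kn\fs(v)}.
\end{equation}
Conversely, let $v$ be an interior velocity. Confine the paths to parallel corridors of slope $v$ and width $L$, at mutual distance at least $L$. By \eqref{eq:local} and the standard estimate for one random walk in a corridor, for large $n$,
\begin{equation}\label{eq:lower}
\sum e^{E}\ge e^{kn(\fs(v)-o_L(1))},\qquad o_L(1)\to0\text{ as }L\to\infty.
\end{equation}

\subsection{Dilute Paths Do Not Bind}
By \eqref{eq:slope}, as we approach the crossing point from inside $\cL$, the density of paths tends to zero. Their velocity tends to the slope of the arctic curve, which is an interior velocity.

\begin{lemma}\label{lem:dilute}
For every $\eta>0$, the crossing point has a neighborhood $\mathcal U$ with the following property. Let $\mathcal K\subset\mathcal U\cap\cL$ be a compact domain with piecewise smooth boundary. With probability $1-O(e^{-c/\e^2})$, the interaction of a path with all the others in one row, averaged over the paths and rows in $\mathcal K$, is at most $\eta$.
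\end{lemma}

\begin{proof}
It suffices to treat $K$ consecutive paths during $n$ steps in a small macroscopic box. Below, $o(\cdot)$ refers to shrinking the box after $\e\to0$. By \eqref{eq:lln}, these paths and their two neighbors lie within $o(n)$ of equally spaced lines of some slope $v$. The spacing is as large as we wish if $\mathcal U$ is small. Condition on the endpoints and on all other paths.

We first bound the conditional partition function from below. Take paths in corridors about these lines, and truncate their height function by the least and greatest ones compatible with the conditioning. The slope is not extremal, so this changes $o(n^2)$ sites near the boundary of the box. The interaction with the outside is $O(n\log n)$. By \eqref{eq:lower}, the partition function is at least $e^{Kn(\fs(v)-\eta')}$, with $\eta'$ as small as we wish.

Next cut the paths into groups of $k$. In a row, the sites of a group lie in an interval containing no other defects. Their interaction with the rest is thus at most $C\log(2+\#\text{sites})$. The mean number of sites per path is bounded, so by \eqref{eq:local} cutting costs at most a factor $e^{CnK(\log k)/k}$.

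Fix $L$ and $\eta''$. Call a group \emph{crowded} at a given time if at least $\eta''k$ of its gaps are at most $L$. In the notation of the Appendix, $|\mathsf T|\le\Xi(b)^ke^{-c\mathsf H}$. Lemma \ref{lem:spectral} then gives $\|\1_{\rm crowded}\mathsf T\|\le\Xi(b)^ke^{-c\sqrt k}$ for large $k$. Hence the configurations in which a fraction $\eta''$ of the pairs (group, time) are crowded have total weight at most
\[ \exp\Big(Kn\Big[\fs(v)+\frac{C\log k-c\eta''\sqrt k}{k}+o(1)\Big]\Big). \]
Choose $k$ large and then $\eta'$ small. With the stated probability, at most a fraction $2\eta''+1/k$ of all gaps are at most $L$.

A path with $r$ sites in a row has interaction at most $C\log(1+r)$ with the others. This improves to $Cr/L$ if both adjacent gaps exceed $L$ and neither it nor a neighbor jumps by $L/4$ or more. The mean of $r$ is bounded. Taking $L$ large and $\eta''$ small, the lemma follows from the Cauchy--Schwarz inequality.
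\end{proof}

\subsection{Proof of Theorem \ref{thm:nostray}}
If the constants differ, some paths follow the bitangent and then turn to follow the arctic curve. We straighten this corner. Detaching the paths from their new neighbors might be expensive, so we leave them in place and delete instead an equal number of paths further inside $\cL$.

\emph{Setup.} Fix a small $\eta$. Center the lattice coordinates $(s,y)$ at the crossing point, and orient $y$ so that the facet lies above. Let $n=\lfloor r/\e\rfloor$ with $r$ small, and work in a box $\mathfrak B$ whose sides are large fixed multiples of $n$. In $\mathfrak B$ the bitangent is $y=as$ for $s<0$, and the arctic curve is within $\eta n/2$ of $y=vs$, where $a<v$. Let $h$ be the integer height function whose level lines are the paths, increasing downward. Path $j$ is the boundary of $\{h\ge j\}$.

On the facet, $X$ is monotone in $x$ and in $t$. So convergence to a constant is locally uniform. If the two constants differ, then for small $\e$ there is an integer $1\le\nu=o(n)$ such that, with $\nu'=\lfloor\eta\nu\rfloor$ and a suitable additive normalization,
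\begin{equation}\label{eq:K1}
|h|\le\nu'\ \text{ for }y\ge\max(as,vs)+\eta n,\qquad|h-\nu|\le\nu'\ \text{ for }vs+\eta n\le y\le as-\eta n.
\end{equation}
For small $\eta$ this requires $a$ to be a possible velocity. By (R2) it is then an interior one.

Apply \eqref{eq:lln} and Lemma \ref{lem:dilute} to the paths with labels of order $\mu n$, for small $\mu$. Outside an exponentially unlikely event, the pigeonhole principle gives $m\in[3\nu,\eta n]$ such that
\begin{equation}\label{eq:K2}
h\ge m\ \text{ for }y\le vs-\eta n,\qquad I(\mathsf B_2,\text{other paths})\le C\eta\nu n.
\end{equation}
Here $\mathsf B_2$ consists of the paths $m-\nu<j\le m$ during $0\le s\le n$. Let $\mathsf B_1$ consist of the paths $\nu'<j\le\nu-\nu'$ during $-n\le s\le0$. It suffices to show that, for $\nu/n$ small, \eqref{eq:K1} and \eqref{eq:K2} hold together with probability at most $e^{-c\nu n}$.

\emph{The new tiling.} Height functions are stable under maxima, minima and adding integers. Let $\Gamma$ be a height function with values in $[-\nu',\nu+\nu']$, whose level lines lie in corridors as in \eqref{eq:lower} along the chord
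\[ y=\tfrac12(a+v)s+\tfrac12(v-a)n+4\eta n. \]
Let $\mathsf C$ consist of its paths $\nu'<j\le\nu-\nu'$ during $|s|\le n$. We let $\mathsf C$ vary and keep the rest of $\Gamma$ fixed.

Choose interior velocities $v_-<a$ and $v_+>v$. Let $\Phi_-,\Phi_0,\Phi_+$ be planar height functions of fixed nonextremal slopes, with level lines of velocities $v_+,v_+,v_-$. Position them so that their levels in $[-\nu',m]$ cross as follows. Those of $\Phi_-$ cross the chord at $s=-n+O(\eta n)$. Those of $\Phi_0$ and $\Phi_+$ cross the band $|y-vs|\le2\eta n$ during $[0,C\eta n]$ and $[n-C\eta n,n]$. In $\mathfrak B$ set
\[ h'=\max\big(h,\ \min(\Gamma,\Phi_-,\Phi_+),\ \min(h+\nu,m,\Phi_0,\Phi_+)\big), \]
where the third entry is used only for $y\le vs+2\eta n$. By \eqref{eq:K1}, it is dominated by the first two entries near that line. So $h'$ is a height function. By \eqref{eq:K1} and \eqref{eq:K2}, it equals $h$ near $\partial\mathfrak B$.

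The functions $h$ and $h+\nu$ describe the same tiling. So $h'$ is obtained from $h$ by erasing $\mathsf B_1$ and $\mathsf B_2$ and drawing $\mathsf C$, apart from changes at the following sites:
\begin{enumerate}
\item[(a)] sites of the paths of $h$ or $h'$ with labels in $(-\nu',\nu']$ or $(\nu-\nu',\nu+\nu']$;
\item[(b)] sites of $\mathsf B_2$, of $\mathsf C$, and of the paths of $h$ or $h'$ with labels at most $\nu+\nu'$, at times within $C\eta n$ of $-n$, $0$ or $n$;
\item[(c)] sites next to a vertex of the band $|y-vs|\le2\eta n$ where $h\le\min(\Phi_0,\Phi_+)\le\min(h+2\nu,m)$.
\end{enumerate}
The sets (a) and (b) have $O(\eta\nu n)$ sites in $\mathfrak B$. The set (c) lies in two boxes of side $O(\eta n)$. Averaging over $\eta n$ possible additive constants in $\Phi_0$ and $\Phi_+$, we can choose them so that (c) also has $O(\eta\nu n)$ sites.

\emph{Energy.} Outside (a)--(c), the families $\mathsf B_1$ and $\mathsf C$ are at distance at least $\eta n$ from the other defects. Hence \eqref{eq:local} and \eqref{eq:K2} give
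\[ E(h)+E(\mathsf C)=E(h')+E(\mathsf B_1)+E(\mathsf B_2)+O(\eta\nu n). \]

\emph{Entropy.} Suppose we know $h',\mathsf B_1,\mathsf B_2$, the integer parameters, the paths in (a), the pieces of paths in (b), and the tiling $h$ around the vertices where $h'=\min(\Phi_0,\Phi_+)\le m$ in the band. These vertices lie in (c), and $h'$ shows where they are. Then we can recover $h$ and $\mathsf C$. Indeed, the recorded paths determine $h$ wherever it differs from $h'$ and $h'\le\nu+\nu'$ or $h'=m$. At the other vertices of the band where $h'>\nu+\nu'$, we have $h=h'$ if $h'>\min(m,\Phi_0,\Phi_+)$, and $h=h'-\nu$ if $h'<\min(m,\Phi_0,\Phi_+)$. The additional data, together with the endpoints of $\mathsf B_1$ and $\mathsf B_2$, take at most $\exp(C\eta\nu n+C\nu\log n)$ values.

Now sum over $h$ and $\mathsf C$. Use \eqref{eq:upper} for $\mathsf B_1,\mathsf B_2$ and \eqref{eq:lower} for $\mathsf C$. The probability of \eqref{eq:K1} and \eqref{eq:K2} is at most
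\[ \exp\Big(\nu n\Big[\fs(a)+\fs(v)-2\fs\big(\tfrac{a+v}2\big)+O(\eta)+o_L(1)\Big]\Big). \]
By strict concavity, the bracket is negative for small $\eta$ and large $L$. Summing over $\nu$ completes the proof.\qed

\section{The Gaussian Free Field}\label{sec:gff}

We now combine the previous sections. We pass to subsequences freely, and use Skorokhod's theorem to make limits in distribution almost sure.

\subsection{Tightness}
\begin{proposition}\label{prop:tight}
For every $k$, the norm $\|\sigma\|_{2k}$ is bounded as $\e\to0$.
\end{proposition}

\begin{proof}
Suppose $\|\sigma\|_{2k}\to\infty$, and let $d\P^*\propto\sigma^{2k}d\P$. The density is at most $C\e^{-2k}$. So under $\P^*$ we still have $H_\e\to\cH$, hence $\e\sigma\to0$, and the events $\mathcal N_\e$ remain exponentially unlikely. Since $\Theta$ is bounded in $L^{2k}$, we have $(1+\Theta)/\sigma\to0$ in $\P^*$-probability.

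By Proposition \ref{prop:apriori} we may assume that $(X,Y,Z)/\sigma$ converges to $(X_*,Y_*,Z_*)$. By \eqref{eq:lin}, $p(p-1)Y_*^\sharp=P_*/Q$, where $P_*$ has norm one and degree less than $d$. The left side vanishes at $p=0,1$. So $Y_*^\sharp=R/Q$ and $Z_*^\sharp=pR/Q$, with $R\ne0$ and $\deg R\le d-3$.

Lemma \ref{lem:time} gives $\E^*\la Y_*,x^n\chi_\delta\ra^{2k}\le C\delta$, so the moments of $Y_*$ vanish at $t=0$ and $t=1$. By Proposition \ref{prop:rational}, near some crossing point $X_*$ takes different constant values on the two sides of the bitangent. This contradicts Theorem \ref{thm:nostray}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Propositions \ref{prop:apriori} and \ref{prop:tight}, we may assume that $\E X\to\bar X$ and $X-\E X\to X^\circ$, with all moments. We use the same notation for $Y$ and $Z$. We must show that $X^\circ$ has the law of $\sqrt{\theta/\pi}\,\fH$.

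\emph{Step 1: the limiting loop equation.} Let $u_1,\dots,u_m$ be real polynomials, and let $M_i$ be the centered particle part of $\mathsf M[u_i]$. By \eqref{eq:lln}, $M_i=\la Y-\E Y,u_i\ra+o(1)$. Subtract from $\mathsf M[u_i]$ the mean of its particle part and the value of its ghost part at $\Delta=p$. The latter is a polynomial in $w$, so Theorem \ref{thm:loop} still applies. The $\Delta_s$-derivative of the ghost part is $\e\frac\theta\kappa U_i(\e s)+O(\e^2)$, where $U_i(t)=\int_t^1\partial_xu_i(z(t'),t')\,dt'$.

The second $\Delta_s$-derivative of $\log(BW)$ is $\e^2\lambda^{(2)}(\e s)+O(\e^3)$. Like $\lambda$, the function $\lambda^{(2)}$ is affine in $J_\e$ and does not involve $\theta$. By the last bound of Lemma \ref{lem:time}, the Laurent coefficients of $\lambda$ and $\lambda^{(2)}$ converge in every $L^k$, uniformly in $t$, to their values for the limit shape. Expand by Lemma \ref{lem:G}, and drop the terms that are polynomial in $w$. We obtain
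\begin{equation}\label{eq:stein0}
\E\oint\phi\,\Big[\frac\cR\e F+p(1-p)Q\int_0^1\Big(\frac\kappa2\big(\lambda_0^2+\lambda_0^{(2)}\big)F+\theta\lambda_0\sum_iU_i\,\partial_iF\Big)dt\Big]dw\longrightarrow0,
\end{equation}
where $F=F(M_1,\dots,M_m)$.

\emph{Step 2: the Gaussian part.} Subtract from \eqref{eq:stein0} the case $F=1$ multiplied by $\E F$. Let $p\neq0,1$ and $f=\phi\,Q(\cdot,p)$. By \eqref{eq:lin} and Proposition \ref{prop:cov},
\[ \E\big[\la X^\circ,f''(x-pt)\ra F\big]=\frac\theta\pi\sum_i\E\big[\la\fH,f''(x-pt)\ra\la\fH,g_i\ra\big]\,\E\,\partial_iF. \]
Here $g_i=-\partial_xu_i$, and $F$ is evaluated at the variables $\la X^\circ,g_i\ra$. This is Wick's recursion. So $X^\circ$ and $\sqrt{\theta/\pi}\,\fH$ have the same law on the test functions $f''(x-pt)$.

Couple the two fields so that they agree on these functions, and let $U=\partial_x(X^\circ-\sqrt{\theta/\pi}\,\fH)$. Then $QU^\sharp$ has no negative powers of $w$. All terms of the Laurent series of $U^\sharp$ have total degree at most $-3$. Hence $U^\sharp=R/Q$ for a random polynomial $R$ with $\deg R\le d-3$. It remains to prove that $R=0$.

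The moments of $U$ vanish at $t=0$ and $t=1$. Indeed, $\operatorname{Var}\la Y^\circ,x^n\chi_\delta\ra\le C\delta$ by Lemma \ref{lem:time}. For $\fH$, use the local coordinate $1/\fp$ near an initial pole. There $t\asymp|\fp|^{-2}$ and the Jacobian of $(x,t)$ is $O(|\fp|^{-1})$. So $\chi_\delta\,dx\,dt$ has density $O(\delta^{-1/2})$ on half discs of radius $O(\delta^{1/2})$, and $\operatorname{Var}\la\fH,x^n\chi_\delta\ra\le C\delta$. The final poles are treated in the same way.

\emph{Step 3: the mean in the frozen region.} With $F=1$, \eqref{eq:stein0} shows that $\E\cR/\e\to\kappa\cR_1$, where the series $\cR_1$ does not depend on $\theta$. Run the whole argument also for the parameter $\theta'=1/\theta$ in the same polygon, and mark its limits by a prime. Since $\kappa\kappa'<0$, the series $\cR_1$ cancels from the transforms of
\[ |\kappa'|\bar Y+|\kappa|\bar Y'\qquad\text{and}\qquad|\kappa'|\bar Z+|\kappa|\bar Z'. \]
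By \eqref{eq:lin} both combinations are rational. So they vanish off $\overline\cL$, the corner lines and the bitangents. On a facet, $\rho$ and $J$ take the extreme values $0$ or $1$. Hence $\bar Y$ and $\bar Y'$ have the same sign there, and so do $\bar Z$ and $\bar Z'$. Each of them therefore vanishes separately, and $\bar X$ is locally constant on that set.

\emph{Step 4: conclusion.} By \eqref{eq:lin}, $(Z^\circ)^\sharp=p(Y^\circ)^\sharp$. So $-\partial_t(X^\circ-\sqrt{\theta/\pi}\,\fH)$ has transform $pR/Q$ and is rational, as is $U$. Since $\fH=0$ outside $\overline\cL$, the limit $\bar X+X^\circ$ of $X$ is constant on each side of each bitangent, near its crossing point and outside $\overline\cL$. By Theorem \ref{thm:nostray} with $\sigma_\e=1$, it has no jump there. Thus the jump of $X^\circ$ is deterministic. It has mean zero, so it vanishes.

Proposition \ref{prop:rational}(b) now gives $R=0$. All moments of the compactly supported $U$ vanish, so $U=0$ and $X^\circ=\sqrt{\theta/\pi}\,\fH$. Since $X-\E X=\theta(h_\e-\E h_\e)$, the theorem follows.\qed

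\appendix
\section{A Spectral Estimate}

Let $\mathsf H$ be multiplication by $\sum_{j\le k}(2-z_j-\bar z_j)$, in the orthonormal Jack basis with parameter $\vartheta$. Index the basis by $x_j=\lambda_j-\vartheta j$. Let $\cV(x)$ be the number of gaps $x_j-x_{j+1}$ that are at most $L$.

\begin{lemma}\label{lem:spectral}
Fix $\vartheta,L,\eta>0$. For large $k$ we have $\|\1_{\cV\ge2\eta k}\,\1_{[0,\sqrt k]}(\mathsf H)\|\le e^{-\sqrt k}$.
\end{lemma}

\begin{proof}
Let $S=\{\cV>\eta k\}$. We first show that the compression $\mathsf H_S$ is at least $2\sqrt k$ for large $k$. Suppose instead that $\la\mathsf H\psi,\psi\ra\le2\sqrt k$ for unit vectors $\psi$ supported on $S$, with $k\to\infty$. Let $\E$ refer to the measure $|\psi|^2$.

\emph{Step 1: an approximate loop equation.} Put $r_i^\pm=\prod_{j\ne i}\big(1\pm\frac\vartheta{x_i-x_j}\big)\ge0$ and
\[ G(z)=\sum_j\log\frac{z-x_j+\vartheta/2}{z-x_j-\vartheta/2},\qquad\text{so that}\qquad e^{\pm G}=1\pm\sum_i\frac{\vartheta r_i^\pm}{z-x_i\mp\vartheta/2}. \]
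Then $\sum_ir_i^\pm=k$. By Lemma \ref{lem:transfer} for particles,
\[ \la\mathsf H\psi,\psi\ra=\sum_{x,i}\Big|\sqrt{r_i^+(x)}\,\psi(x)-\sqrt{r_i^-(x+\1_i)}\,\psi(x+\1_i)\Big|^2. \]
The Cauchy--Schwarz inequality gives $\E\sum_ir_i^-f_i(x)=\E\sum_ir_i^+f_i(x+\1_i)+O(k^{3/4}\sup|f_i|)$.

Let $|\Psi(G)|\le C\min(1,|G|)$, and take $f_i=\int\Psi(G)\,dz/(z-x_i+\vartheta/2)$ over the line $\Im z=R$. Since $\int|G|^2\le Ck$, we have $f_i=O(\log k)$. Write $u=e^G+e^{-G}-2$, and let $G^i$ be $G$ for the configuration $x+\1_i$. For fixed $R$ we obtain
\begin{equation}\label{eq:app}
\E\int u\,\Psi(G)\,dz=\vartheta\,\E\sum_ir_i^+\int\Big(\frac{\Psi(G)}{z-x_i-\vartheta/2}-\frac{\Psi(G^i)}{z-x_i-1+\vartheta/2}\Big)dz+o(k).
\end{equation}

\emph{Step 2: clusters are finite.} Take $\Psi=\bar u/(1+|u|)$ and $R$ large, and put $m=\min(1,|G|)$. Since $|\Im G|<\pi$, we have $u\Psi\asymp m^4e^{|\Re G|}$. Also $G^i-G=O(|z-x_i|^{-2})$ and $\sum_ir_i^+|z-x_i|^{-2}\le C|\Im e^G|/R$. So the integrand on the right, summed over $i$, is at most
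\[ Ce^{|\Re G|}\,|\Im G|\,(m+1/R)^2/R\le\tfrac12u\Psi+C|\Im G|/R^3. \]
Since $\int|\Im G|=\pi\vartheta k$, we get $\E\int m^4\le Ck/R^3+o(k)$.

Choose a particle $j$ uniformly. The number of particles within $R$ of $\Re z$ is at most $CR\,m(z)$. By Harnack's inequality for Nevanlinna functions, $\E\big(R\,m(x_j+\ii R)\big)^3\le C+o(1)$ for every large $R$. Pass to a subsequence along which the configuration seen from $x_j$ and the function $G(x_j+\cdot)$ converge in law. For the limit $G_\infty$, the family $RG_\infty(\ii R)$ is tight as $R\to\infty$. So the limiting configuration has a finite number $n\ge1$ of particles, and $RG_\infty(R\xi)\to\vartheta n/\xi$.

\emph{Step 3: clusters are single particles.} Now take $\Psi(G)=R\,\psi_0(RG)$, where $\psi_0(g)=\bar g^2\chi(g)$ and $\chi\ge0$ is smooth with compact support in the lower half plane. Insert in \eqref{eq:app} the partition of unity given by the imaginary parts of the summands of $G$, divided by $\Im G$. Put $z=x_j+R\xi$ in the $j$th term.

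After dividing by $k$, the integrands are $O(|\xi|^{-2})$, so we may let $k\to\infty$ and then $R\to\infty$. The weight of the $j$th term tends to $1/n$. Since $R(e^G-1)\to\vartheta n/\xi$, the rates $r_i^+$ concentrate at $\xi=0$ with total mass $n$. Moving one particle there changes $RG$ by $\vartheta/(R\xi^2)$ to leading order. We get
\[ \E\,\frac1n\int\Big(\frac{\vartheta^2n^2-\vartheta(\vartheta-1)n}{\xi^2}\,\psi_0-\frac\vartheta\xi\,\frac{d\psi_0}{d\xi}\Big)d\xi=0,\qquad\psi_0=\psi_0(\vartheta n/\xi),\quad\Im\xi=1. \]
Integration by parts turns this into
\[ \E\Big[n(n-1)(\vartheta n+1)\int\chi(\vartheta n/\xi)\,|\xi|^{-4}d\xi\Big]=0. \]
Since $\chi$ is arbitrary, $n=1$ almost surely. But $\psi$ is supported on $S$, so $n\ge2$ with probability at least $\eta$. This contradiction proves $\mathsf H_S\ge2\sqrt k$.

\emph{Step 4: an Agmon estimate.} Let $\Pi=\1_{[0,\sqrt k]}(\mathsf H)$ and $\Omega=\exp(ck^{-1/4}(\cV-\eta k))$, with $c$ small. The off-diagonal entries of $\mathsf H$ have one sign, and they change $\cV$ by at most $2$. So the Hermitian part of $\Omega\mathsf H_S\Omega^{-1}$ is at least $\frac32\sqrt k$. The operator $\mathsf X=\Omega\1_S\Pi$ satisfies
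\[ (\Omega\mathsf H_S\Omega^{-1})\mathsf X-\mathsf X(\mathsf H\Pi)=-\Omega\1_S\mathsf H\1_{S^c}\Pi, \]
and the right side has norm $O(k)$. Since $\mathsf H\Pi\le\sqrt k$, this gives $\|\mathsf X\|\le C\sqrt k$. On $\{\cV\ge2\eta k\}$ we have $\Omega\ge\exp(c\eta k^{3/4})$, and the lemma follows.
\end{proof}

\end{document}
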